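\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks,citecolor=blue,linkcolor=magenta]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathop{\bf E}}
\renewcommand{\Pr}{\operatorname{\bf Pr}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\sd}{\texttt{sd}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{definition}{Definition}

\title{Unidimensional Scaling with Relative Error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The unidimensional scaling problem is to place $n$ points on the real line so that their pairwise distances are as close as possible, in $\ell_p$ norm, to given dissimilarities. The problem is NP-hard. A paper of [Dhamdhere '04] gave an $O(\log n)$-approximation and left open whether there is a polynomial time approximation scheme, and [Anderson et al.\ '25] gave a scheme with additive error. We answer the question: for every fixed $0<p<\infty$, there is a deterministic $(1+\eps)$-approximation running in time $2^{\poly(1/\eps)}\poly(n)$. Our approach follows the observation of [Ban et al.\ '19] that a regularized problem can be sketched down to its statistical dimension, after which the sketch can be guessed. The scaling problem has no regularizer, so we construct one that an optimal solution is guaranteed to satisfy, and we bound the statistical dimension of the pairwise interactions relative to it.
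\end{abstract}

\section{Introduction}

In the unidimensional scaling problem, the input is a symmetric matrix $D\in\R_{\ge0}^{n\times n}$ with zero diagonal, and the task is to choose coordinates $x_1,\dots,x_n\in\R$ that minimize
\[
\cost(x)=\sum_{i<j}\big|\,D_{ij}-|x_i-x_j|\,\big|^p .
\]
Here $p>0$ is a fixed constant, and $D$ need not satisfy the triangle inequality. We write $\OPT$ for the minimum. In the approximate version of the problem we are also given $\eps\in(0,1)$, and we want $x$ with
\begin{equation}\label{eqn:guarantee}
\cost(x)\le(1+\eps)\,\OPT .
\end{equation}

For $p=2$ the objective is the raw stress of multidimensional scaling \cite{Kru64}, and the problem is also called $1$-Euclidean Metric Violation \cite{ABH25}. For $p=1$ it is the total additive distortion of an embedding into the line \cite{Dha04}. The problem arises whenever objects must be laid out along one axis from noisy pairwise measurements. Examples are seriation \cite{Def78} and the mapping of markers along a chromosome \cite{HIL03}.

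The difficulty lies in the order of the points, since for $p\ge1$ the problem is convex once the order is fixed. It is NP-hard for $p=1$ and $p=2$ \cite{CD06}. If the sum is replaced by a maximum, then a $2$-approximation is known and a factor below $7/5$ is NP-hard \cite{HIL03}.

For finite $p\ge1$, the best multiplicative guarantee we know of is due to Dhamdhere \cite{Dha04}. He preserves the distances to one pivot point, uses a multicut algorithm to decide on which side of the pivot each other point lies, and obtains cost $O(\log n)\cdot\OPT$. He left open whether (\ref{eqn:guarantee}) can be achieved in polynomial time for every fixed $\eps$. Anderson, Bakshi and Hopkins \cite{ABH25} restate this question and make progress on it. For $p=2$, in any fixed dimension, they find in polynomial time an embedding of cost $\OPT+\eps\|D\|_F^2$. This gives no multiplicative guarantee when the data fit a line well, because $\OPT$ is then far smaller than $\|D\|_F^2$.

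There are also exact exponential time methods and local search heuristics for the problem \cite{Def78,HAM02}, and additive approximations for the related Kamada--Kawai objective \cite{DHK21}. Relative error schemes are known for dense minimization problems over finite alphabets \cite{KS09} and for several kinds of low rank approximation \cite{RSW16,BWZ19,CFG24,ABH26}. They do not apply here, as the coordinates are real numbers of widely varying scales and the matrix $(|x_i-x_j|)_{i,j}$ typically has full rank.

\subsection{Our Contributions}

We show that for every fixed $0<p<\infty$, guarantee (\ref{eqn:guarantee}) can be achieved deterministically in time $2^{\poly(1/\eps)}\poly(n)$, with no assumption on $D$ (Theorem~\ref{thm:main}). This answers Dhamdhere's question, and the degree of the polynomial in $n$ does not depend on $\eps$. By the hardness result of \cite{HIL03}, the theorem cannot be extended to $p=\infty$ unless $\mathrm{P}=\mathrm{NP}$. Our proof is specific to the line, and we do not resolve the corresponding question in two or more dimensions.

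We start from an idea that Ban, Woodruff and Zhang \cite{BWZ19} used for weighted low rank approximation. When a problem is regularized, the directions that are weak compared with the regularizer need not be preserved. The part of the solution that has to be guessed then has size governed by the following quantity, which can be much smaller than the rank.

\begin{definition}
The statistical dimension of a matrix $M$ with singular values $\sigma_l$, at regularization $\lambda>0$, is $\sd_\lambda(M)=\sum_l\sigma_l^2/(\sigma_l^2+\lambda)$.
\end{definition}

{\bf Constructing a Regularizer:} Suppose we hold an embedding of cost at most $B$. We describe any other embedding by saying, for each point, whether it is reflected about a pivot and how far it is then shifted. We charge each point separately for these two moves. An optimal embedding may have a huge total charge, since reflecting a group of points together can be cheap even when reflecting any one of them is expensive. Our structural theorem shows that $O(\log n)$ bits of advice remove this obstacle. They yield a reference embedding from which an optimal one is reached with total charge $O(B)$. We use the charge as our regularizer.

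{\bf Bounding the Statistical Dimension:} Sort the points by decreasing distance from the pivot. We show that, up to error $\eps B$, the interaction between the moves of the $i$-th and $j$-th points is at most $\poly(1/\eps)/\max(i,j)$ times the geometric mean of their charges. Since $\sum_{i,j}\max(i,j)^{-2}=O(\log n)$, the normalized matrix of interactions has statistical dimension $\poly(1/\eps)\log n$. We guess a sketch of that dimension, which leaves a linear program, and obtain cost $\OPT+\eps B$. Repeating this $O(\log(n/\eps))$ times gives (\ref{eqn:guarantee}) in time $n^{\poly(1/\eps)}$.

{\bf Removing $\eps$ from the Exponent of $n$:} Points whose indices differ by a large factor interact weakly. We use this to cut the sorted list into windows that can be solved separately. Each window has statistical dimension $\poly(1/\eps)$, which gives the final running time.

\section{Preliminaries}

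We write $[n]=\{1,\dots,n\}$, and we let $\|\cdot\|$ denote the Euclidean norm of a vector and the spectral norm of a matrix. The notation $a\lesssim b$ means $a\le Cb$ for a constant $C$ that depends only on $p$. Constants in $O(\cdot)$ and exponents in $\poly(\cdot)$ may also depend on $p$. We suppress the polynomial dependence of running times on the bit length of $D$, and discuss numerical precision at the end of Section~\ref{sec:windows}. The minimum $\OPT$ is attained, since after fixing $x_1=0$ the cost is continuous and tends to infinity with $\|x\|$.

We use $|a+b|^p\lesssim|a|^p+|b|^p$ without comment. For all real $a,b$ and all $\gamma\in(0,1]$ we also have
\begin{align}
\big|\,|a+b|-|a-b|\,\big|&=2\min(|a|,|b|),\label{eqn:flip}\\
\big|\,|a+b|^p-|a|^p\,\big|&\lesssim\gamma|a|^p+\gamma^{-p}|b|^p.\label{eqn:young}
\end{align}
For (\ref{eqn:young}), if $|b|\le\gamma|a|$ then the left side is $O(\gamma|a|^p)$, because $t\mapsto t^p$ is bounded on $[0,2]$ and differentiable at $1$. Otherwise the left side is at most $(|a|+|b|)^p\le(2|b|/\gamma)^p$.

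The next definitions are relative to a \emph{reference} embedding $y\in\R^n$. We put $r_i=|y_i|$, and we always renumber the points (and permute $D$ to match) so that $r_1\ge\dots\ge r_n$.

\begin{definition}
A \emph{label} is a pair $z=(s,\delta)\in\{0,1\}\times\R$. It places point $i$ at $y_i(z)=(-1)^sy_i+\delta$, and its \emph{charge} at $i$ is
\[
\nu_i(z)=n|\delta|^p+s\,\phi_i,\qquad\text{where}\quad\phi_i=\sum_{j=1}^n\min(r_i,r_j)^p .
\]
We write $0$ for the label $(0,0)$. The cost of the pair $i\ne j$ under labels $z,z'$ is
\[
f_{ij}(z,z')=\big|\,D_{ij}-|y_i(z)-y_j(z')|\,\big|^p .
\]
\end{definition}

\begin{definition}
A reference $y$ is \emph{$\beta$-good} if $\cost(y)\le\beta$ and there are labels $z_1,\dots,z_n$ with $\sum_i\nu_i(z_i)\le\beta$ such that $(y_i(z_i))_{i\in[n]}$ is an optimal embedding.
\end{definition}

For $z=(s,\delta)$ and any $i,j\in[n]$, possibly equal, let $u_{ij}(z)=|\delta|+2s\min(r_i,r_j)$. This quantity controls the effect of moving $i$ on its distance to $j$.

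\begin{lemma}\label{lem:moves}
Let $z=(s,\delta)$ and $z'=(s',\delta')$ be labels.
\begin{enumerate}
\item[(a)] For every $t\in\R$, $\big|\,|y_i(z)-t|-|y_i-t|\,\big|\le|\delta|+2s\min(r_i,|t|)\le u_{ii}(z)$.
\item[(b)] $u_{ij}(z)^p\lesssim\nu_i(z)/\max(i,j)$ for all $i,j$, and $\sum_ju_{ij}(z)^p\lesssim\nu_i(z)$.
\item[(c)] For $i\ne j$, $\big|\,|y_i(z)-y_j(z')|-|y_i-y_j|\,\big|\le u_{ij}(z)+u_{ji}(z')$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a) and (c), first remove the shifts by the triangle inequality and then apply (\ref{eqn:flip}). In (c), the reflections change the distance only if $s\ne s'$, and then by $2\min(r_i,r_j)$. For (b), every $l\le\max(i,j)$ has $r_l\ge\min(r_i,r_j)$, so $\phi_i\ge\max(i,j)\min(r_i,r_j)^p$. Also $n\ge\max(i,j)$. This gives the first bound, and the second follows from the definition of $\phi_i$.
\end{proof}

\subsection{Previous Techniques}

Guessing a small sketch of an unknown optimal solution is due to \cite{RSW16}. Sketches whose size is the statistical dimension appear in \cite{ACW17}, and \cite{BWZ19} combined the two ideas. Those papers use random sketches. Ours is spanned by eigenvectors, and enumerating over such a subspace is a known method for indefinite quadratic programs \cite{Vav92} and for constraint satisfaction \cite{Kol11,ABS15}; see also \cite{FK99}. Describing points by their side of a pivot is from \cite{Dha04}. Refining a coarse solution by means of an additive approximation is familiar from dense minimization problems \cite{KS09}. The windows of Section~\ref{sec:windows} use the shifting technique of \cite{Bak94}.

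Our proofs rely on two standard facts. Linear programs can be solved in polynomial time. And by the Schur test, a symmetric matrix $N$ with non-negative entries has $\|N\|\le c$ whenever $Nw\le cw$ entrywise for some vector $w$ with positive entries.

\section{Regularizing the Scaling Problem}\label{sec:reg}

In this section we show how to pass from any embedding to a short list of references, one of which is good.

\begin{theorem}\label{thm:reg}
There is a constant $C_0$, depending only on $p$, with the following property. Given $x\in\R^n$, one can compute in polynomial time a list of at most $2n^2$ references such that, for every $B\ge\cost(x)$, one of them is $C_0B$-good.
\end{theorem}

Comparing $x$ with an optimal embedding tells us that few \emph{pairs} of points are reflected differently. We need a bound on a sum over single points. The pair weights $\min(r_i,r_j)^p$ form a positive combination of cliques on prefixes of the sorted list. Within a clique we can compare each point with a majority, and one majority for each power of two is enough.

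\begin{proof}
Let $x^*$ be optimal and let $e_{ij}=\big|\,|x^*_i-x^*_j|-|x_i-x_j|\,\big|$. Both embeddings cost at most $B$, so $\sum_{i<j}e_{ij}^p\lesssim B$. By averaging, some pivot $a$ has $\sum_ie_{ia}^p\lesssim B/n$. Translate both embeddings so that $x_a=x^*_a=0$. Put $r_i=|x_i|$, and renumber so that $r_1\ge\dots\ge r_n$, breaking ties by a fixed rule.

Choose $\chi_i\in\{\pm1\}$ with $\chi_ix_ix^*_i\ge0$, and let $\delta_i=x^*_i-\chi_ix_i$. Then $|\delta_i|=\big|\,|x^*_i|-|x_i|\,\big|$ is the error $e_{ia}$ against the pivot, so
\begin{equation}\label{eqn:shifts}
n\sum_i|\delta_i|^p\lesssim B .
\end{equation}
If $\chi_i\ne\chi_j$, then by (\ref{eqn:flip})
\[
2\min(r_i,r_j)=\big|\,|\chi_ix_i-\chi_jx_j|-|x_i-x_j|\,\big|\le e_{ij}+|\delta_i|+|\delta_j| .
\]
Taking $p$-th powers, summing, and using (\ref{eqn:shifts}) gives
\begin{equation}\label{eqn:pairs}
\sum_{i<j:\ \chi_i\ne\chi_j}\min(r_i,r_j)^p\lesssim B .
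\end{equation}

Let $\omega_m=r_m^p-r_{m+1}^p\ge0$, with $r_{n+1}=0$. Then
\[
\min(r_i,r_j)^p=\sum_{m\ge\max(i,j)}\omega_m\qquad\text{and}\qquad\phi_i=\sum_{m\ge i}m\,\omega_m .
\]
For $m\in[n]$, let $g_m$ be a majority sign among the first $2^{\lfloor\log_2m\rfloor}$ of the $\chi_i$, with ties going to $+1$. For a sign $\chi$ define
\[
\psi_i(\chi)=\sum_{m\ge i}m\,\omega_m\,\one[\chi\ne g_m].
\]

\begin{claim}\label{claim:unary}
$\sum_i\psi_i(\chi_i)\lesssim B$.
\end{claim}

\begin{proof}
Let $k_m$ be the number of $i\le m$ with $\chi_i\ne g_m$. By the choice of $g_m$ we have $m-k_m\ge\frac12\cdot2^{\lfloor\log_2m\rfloor}\ge m/4$. The left side of (\ref{eqn:pairs}) therefore equals
\[
\sum_m\omega_m\,k_m(m-k_m)\ \ge\ \frac14\sum_mm\,\omega_mk_m\ =\ \frac14\sum_i\psi_i(\chi_i).\qedhere
\]
\end{proof}

Let $\hat\chi_i$ be a sign that minimizes $\psi_i$, and define the reference $y_i=\hat\chi_ix_i$. It has $|y_i|=r_i$. Since $\psi_i(+1)+\psi_i(-1)=\phi_i$, any $i$ with $\chi_i\ne\hat\chi_i$ has $\psi_i(\chi_i)\ge\phi_i/2$. Now take the labels $z_i=(\one[\chi_i\ne\hat\chi_i],\delta_i)$. They satisfy $y_i(z_i)=x^*_i$, and (\ref{eqn:shifts}) and Claim~\ref{claim:unary} give $\sum_i\nu_i(z_i)\lesssim B$. By parts (c) and (b) of Lemma~\ref{lem:moves},
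\[
\cost(y)\lesssim\cost(x^*)+\sum_{i\ne j}u_{ij}(z_i)^p\lesssim B .
\]
So $y$ is $C_0B$-good for a suitable $C_0$.

Finally, $y$ is determined by $x$, the pivot $a$, and the $\lfloor\log_2n\rfloor+1$ signs $g_1,g_2,g_4,\dots$. There are at most $n\cdot2n$ choices for these, and we list them all.
\end{proof}

\section{Pairwise Interaction Sketches}\label{sec:sketch}

In this section we show that, on solutions of small charge, the cost is close to a quadratic function of small statistical dimension. Fix a reference $y$, a budget $\beta>0$ and an accuracy $\gamma\in(0,1/2)$, and put $\theta=\gamma^{p+1}$. Let $\tau$ be the largest integer power of two with $n^2\tau^p\le\theta\beta$, and define
\[
Z=\{(s,\delta):\ s\in\{0,1\},\ \delta\in\tau\Z,\ n|\delta|^p\le\beta\}.
\]
This set has $O((n/\theta)^{1/p})$ labels.

A \emph{mixed assignment} $\mu=(\mu_1,\dots,\mu_n)$ consists of one probability distribution on $Z$ for each point. Labels $z_i\sim\mu_i$ are always drawn independently. We write
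\[
\cost(\mu)=\sum_{i<j}\Ex f_{ij}(z_i,z_j),\qquad\nu_I(\mu)=\sum_{i\in I}\Ex\nu_i(z_i),\qquad\nu(\mu)=\nu_{[n]}(\mu).
\]

\begin{lemma}\label{lem:grid}
If $y$ is $\beta$-good, then there is a mixed assignment $\mu^*$ with $\nu(\mu^*)\le\beta$ and $\cost(\mu^*)\le\OPT+O(\gamma\beta)$.
\end{lemma}

\begin{proof}
Take the labels of an optimal embedding with total charge at most $\beta$, and round every shift toward zero to a multiple of $\tau$. No charge increases, so the new labels lie in $Z$. Every distance changes by at most $2\tau$. By (\ref{eqn:young}), the cost increases by $O(\gamma\,\OPT+\gamma^{-p}n^2\tau^p)$, which is $O(\gamma\beta)$ because $\OPT\le\cost(y)\le\beta$. Let $\mu^*$ be the point mass on these labels.
\end{proof}

\begin{theorem}\label{thm:sketch}
Suppose $\cost(y)\le\beta$. There are numbers $A,L\le\poly(1/\gamma)$, with $L\ge1$, such that in time $\poly(n/\gamma)$ one can compute linear maps $\mu_i\mapsto\lin_i(\mu_i)\in\R$ and $\mu_i\mapsto\xi_i(\mu_i)\in\R^A$, and a symmetric matrix $M$ made of $A\times A$ blocks $M_{ij}$ for $i,j\in[n]$, with the following properties.
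\begin{enumerate}
\item[(i)] $\|\xi_i(\mu_i)\|^2\le\Ex\nu_i(z_i)$ for every $i$ and every $\mu_i$.
\item[(ii)] $\|M_{ij}\|_F\le L/\max(i,j)$ for all $i,j$.
\item[(iii)] Let $\xi$ be the concatenation of the $\xi_i(\mu_i)$, and let $\Phi(\mu)=\sum_i\lin_i(\mu_i)+\xi^TM\xi$. Whenever $\nu(\mu)\le3\beta$,
\[
|\cost(\mu)-\cost(y)-\Phi(\mu)|\lesssim\gamma\beta .
\]
\end{enumerate}
\end{theorem}

The block size $A$ must not depend on $n$, although $|Z|$ does. We will keep the effect of each single move exactly, in the linear term. In the interaction between two moves we will ignore large shifts, because few points can afford one. We then clip the remaining interactions at the level required by (ii).

\begin{proof}
Define
\begin{align*}
\lin_i(\mu_i)&=\sum_{j\ne i}\Ex\big[f_{ij}(z_i,0)-f_{ij}(0,0)\big],\\
h_{ij}(z,z')&=f_{ij}(z,z')-f_{ij}(z,0)-f_{ij}(0,z')+f_{ij}(0,0).
\end{align*}
Since $f_{ij}(z,z')=f_{ji}(z',z)$, we have the identity
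\begin{equation}\label{eqn:expand}
\cost(\mu)=\cost(y)+\sum_i\lin_i(\mu_i)+\sum_{i<j}\Ex h_{ij}(z_i,z_j).
\end{equation}

Call a label $z=(s,\delta)$ \emph{large} if $|\delta|^p>\beta/(\theta n)^2$. Let $\pi z=(s,0)$ if $z$ is large, and $\pi z=z$ otherwise. The map $\pi$ increases neither $\nu_i$ nor $u_{ij}$. Its image $Z_0$ has $A=O(\theta^{-3/p})$ elements.

Fix $\mu$ with $\nu(\mu)\le3\beta$, and write $z_i=(s_i,\delta_i)$. Let
\[
\rho_{ij}(z,z')=f_{ij}(0,0)+u_{ij}(z)^p+u_{ji}(z')^p .
\]
We will use three estimates:
\begin{equation}\label{eqn:three}
\sum_{i<j}\Ex\rho_{ij}(z_i,z_j)\lesssim\beta,\qquad\sum_i\Ex|\delta_i|^p\le\frac{3\beta}{n},\qquad\sum_i\Pr[z_i\text{ is large}]\le3\theta^2n .
\end{equation}
The first follows from $\cost(y)\le\beta$ and Lemma~\ref{lem:moves}(b). The second follows from the definition of $\nu_i$, and the third follows from the second by Markov's inequality.

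Our first claim says that the interaction between two moves is controlled by the smaller of them.

\begin{claim}\label{claim:rect}
Let $i\ne j$, let $a_1,a_2\in\{0,\pi z,z\}$, and let $b_1,b_2\in\{0,\pi z',z'\}$. Suppose that switching the label of $i$ from $a_1$ to $a_2$ changes the distance between $i$ and $j$ by at most $t_1$, whether $j$ has label $b_1$ or $b_2$. Suppose likewise that switching $j$ from $b_1$ to $b_2$ changes it by at most $t_2$, whether $i$ has label $a_1$ or $a_2$. Then
\[
\big|f_{ij}(a_2,b_2)-f_{ij}(a_2,b_1)-f_{ij}(a_1,b_2)+f_{ij}(a_1,b_1)\big|\lesssim\gamma\,\rho_{ij}(z,z')+\gamma^{-p}\min(t_1,t_2)^p .
\]
\end{claim}

\begin{proof}
By Lemma~\ref{lem:moves}(c), each of the four terms is $O(\rho_{ij}(z,z'))$. Group them into two differences in which only the label of $i$ changes, and apply (\ref{eqn:young}) to each. This proves the bound with $t_1$. The other grouping proves it with $t_2$.
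\end{proof}

\begin{claim}\label{claim:large}
$\sum_{i<j}\Ex\big|h_{ij}(z_i,z_j)-h_{ij}(\pi z_i,\pi z_j)\big|\lesssim\gamma\beta$.
\end{claim}

\begin{proof}
We apply $\pi$ to one argument at a time. Each step produces a difference of the form $h_{ij}(z_i,b)-h_{ij}(\pi z_i,b)$ with $b\in\{z_j,\pi z_j\}$, for an ordered pair $i\ne j$. This difference vanishes unless $z_i$ is large. It is the expression in Claim~\ref{claim:rect} with $(a_1,a_2)=(\pi z_i,z_i)$ and $(b_1,b_2)=(0,b)$. We may take $t_1=|\delta_i|$ and, by Lemma~\ref{lem:moves}(a), $t_2=u_{jj}(z_j)$. By Lemma~\ref{lem:moves}(b), $t_2^p\lesssim\nu_j(z_j)/j$.

Using $t_1$ when $j\le\theta n$ and $t_2$ when $j>\theta n$, we get
\[
|h_{ij}(z_i,b)-h_{ij}(\pi z_i,b)|\lesssim\gamma\,\rho_{ij}(z_i,z_j)+\gamma^{-p}\left(\one[j\le\theta n]\,|\delta_i|^p+\one[z_i\text{ is large}]\,\frac{\nu_j(z_j)}{\theta n}\right).
\]
Sum over $i\ne j$ and take expectations. Since $z_i$ and $z_j$ are independent, (\ref{eqn:three}) bounds the result by a constant times
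\[
\gamma\beta+\gamma^{-p}\left(\theta n\cdot\frac{3\beta}{n}+3\theta^2n\cdot\frac{3\beta}{\theta n}\right)=13\gamma\beta.\qedhere
\]
\end{proof}

\begin{claim}\label{claim:kernel}
There is a constant $C\ge1$ such that for all $i<j$ and all labels $a=(s,\delta)$ and $b=(s',\delta')$,
\[
|h_{ij}(a,b)|\le\frac{C\gamma^{-p}}{\theta}\cdot\frac{\sqrt{\nu_i(a)\nu_j(b)}}{j}+C\gamma\,\rho_{ij}(a,b)+C\gamma^{-p}\,\one[i\le\theta n]\,|\delta'|^p .
\]
\end{claim}

\begin{proof}
Apply Claim~\ref{claim:rect} with $(a_1,a_2)=(0,a)$ and $(b_1,b_2)=(0,b)$. As before we may take $t_2=u_{jj}(b)$, so $t_2^p\lesssim\nu_j(b)/j$. Both positions of $j$ have absolute value at most $r_j+|\delta'|$, so by Lemma~\ref{lem:moves}(a) we may take
\[
t_1=|\delta|+2s\min(r_i,\,r_j+|\delta'|).
\]
If $i>\theta n$, then $t_1\le u_{ii}(a)$ gives $t_1^p\lesssim\nu_i(a)/i\le\nu_i(a)/(\theta j)$. If $i\le\theta n$, then $t_1\le u_{ij}(a)+2|\delta'|$ gives $t_1^p\lesssim\nu_i(a)/j+|\delta'|^p$. In both cases
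\[
\min(t_1,t_2)^p\lesssim\frac{\min(\nu_i(a),\nu_j(b))}{\theta j}+\one[i\le\theta n]\,|\delta'|^p .
\]
The claim follows because the minimum of two numbers is at most their geometric mean.
\end{proof}

Put $\Gamma=C\gamma^{-p}/\theta$. For $i<j$ and $a,b\in Z_0$, let $H_{ij}(a,b)$ be the number closest to $h_{ij}(a,b)$ among those of absolute value at most $\Gamma\sqrt{\nu_i(a)\nu_j(b)}/j$. Then $|h_{ij}(a,b)-H_{ij}(a,b)|$ is at most the sum of the last two terms in Claim~\ref{claim:kernel}. By (\ref{eqn:three}),
\begin{equation}\label{eqn:clip}
\sum_{i<j}\Ex\big|h_{ij}(\pi z_i,\pi z_j)-H_{ij}(\pi z_i,\pi z_j)\big|\lesssim\gamma\beta+\gamma^{-p}\cdot\theta n\cdot\frac{\beta}{n}=2\gamma\beta .
\end{equation}

Now index coordinates by $Z_0$ and define
\[
\xi_i(\mu_i)_a=\sqrt{\nu_i(a)}\,\Pr[\pi z_i=a],\qquad(M_{ij})_{ab}=\frac{H_{ij}(a,b)}{2\sqrt{\nu_i(a)\nu_j(b)}}\quad\text{for }i<j .
\]
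If the denominator is zero then so is $H_{ij}(a,b)$, and we set the entry to zero. Let $M_{ji}=M_{ij}^T$ and $M_{ii}=0$.

Property (i) holds because $\|\xi_i\|^2\le\sum_a\nu_i(a)\Pr[\pi z_i=a]\le\Ex\nu_i(z_i)$. Property (ii) holds with $L=A\Gamma$. By independence, $\xi^TM\xi=\sum_{i<j}\Ex H_{ij}(\pi z_i,\pi z_j)$, so (iii) follows from (\ref{eqn:expand}), Claim~\ref{claim:large} and (\ref{eqn:clip}).
\end{proof}

We record what property (ii) says about the spectrum. For $I\subseteq[n]$, let $M_I$ be the principal submatrix formed by the blocks $M_{ij}$ with $i,j\in I$.

\begin{lemma}\label{lem:spectrum}
Let $M$ be as in Theorem~\ref{thm:sketch}.
\begin{enumerate}
\item[(a)] Let $K\ge1$ be an integer. Suppose a symmetric matrix $M'$ is obtained by zeroing blocks of $M$, including all those with $\max(i,j)<K\min(i,j)$. Then $\|M'\|\le5L/\sqrt K$. In particular $\|M\|\le5L$.
\item[(b)] If $I=\{a,a+1,\dots,b\}$, then $\sd_{\gamma^2}(M_I)\le2L^2\gamma^{-2}\,(1+\ln(b/a))$.
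\end{enumerate}
\end{lemma}

\begin{proof}
For (a), let $N_{ij}=\one[\max(i,j)\ge K\min(i,j)]/\max(i,j)$. For any block vector $\xi$ we have $|\xi^TM'\xi|\le L\sum_{i,j}N_{ij}\|\xi_i\|\|\xi_j\|$, so $\|M'\|\le L\|N\|$. Apply the Schur test with $w_j=j^{-1/2}$:
\[
(Nw)_i\le\frac1i\sum_{j\le i/K}j^{-1/2}+\sum_{j\ge Ki}j^{-3/2}\le\frac{2}{\sqrt{Ki}}+\frac{3}{\sqrt{Ki}}=\frac{5}{\sqrt K}\,w_i .
\]
For (b), at most $2m$ ordered pairs have $\max(i,j)=m$. Hence
\[
\gamma^2\,\sd_{\gamma^2}(M_I)\le\|M_I\|_F^2\le2L^2\sum_{m=a}^b\frac1m\le2L^2(1+\ln(b/a)).\qedhere
\]
\end{proof}

\section{Algorithms}\label{sec:alg}

In this section we combine the two structural theorems into an approximation scheme. The only non-convex part of $\Phi$ is its quadratic term. A sketch of $\xi$ whose size is the statistical dimension determines that term up to a small error.

\subsection{Guessing the Sketch}

For $I\subseteq[n]$, let $\xi_I$ be the concatenation of the $\xi_i$ with $i\in I$, and let
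\[
\Phi_I(\mu)=\sum_{i\in I}\lin_i(\mu_i)+\xi_I^TM_I\xi_I .
\]
This depends only on $(\mu_i)_{i\in I}$.

\begin{lemma}\label{lem:guess}
Given $I\subseteq[n]$ and $b>0$, one can find in time $(L/\gamma)^{O(\sd_{\gamma^2}(M_I))}\poly(n/\gamma)$ distributions $(\mu_i)_{i\in I}$ with $\nu_I(\mu)\le b$ and
\[
\Phi_I(\mu)\le\min_{\mu':\ \nu_I(\mu')\le b}\Phi_I(\mu')+O(\gamma b).
\]
\end{lemma}

\begin{proof}
Let $\lambda_1,\dots,\lambda_\ell$ be the eigenvalues of $M_I$ of absolute value greater than $\gamma$. Let the rows of $S$ be corresponding orthonormal eigenvectors. Each of these eigenvalues contributes more than $1/2$ to the statistical dimension, so $\ell\le2\,\sd_{\gamma^2}(M_I)$. If $\nu_I(\mu)\le b$, then $\|\xi_I\|^2\le b$ by Theorem~\ref{thm:sketch}(i), and therefore
\begin{equation}\label{eqn:tail}
\Big|\xi_I^TM_I\xi_I-\sum_{l=1}^\ell\lambda_l\,(S\xi_I)_l^2\Big|\le\gamma b .
\end{equation}

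If $\ell=0$, it suffices to minimize $\sum_{i\in I}\lin_i$ subject to $\nu_I\le b$, which is a linear program. Otherwise put $\alpha=\gamma\sqrt b/(L\sqrt\ell)$. For every $w\in(\alpha\Z)^\ell$ with $\|w\|\le2\sqrt b$, solve the linear program
\[
\text{minimize }\sum_{i\in I}\lin_i(\mu_i)\qquad\text{subject to}\qquad\nu_I(\mu)\le b,\qquad\|S\xi_I(\mu)-w\|_\infty\le\alpha ,
\]
whose variables are the probability vectors $\mu_i$. Among the solutions found, return one with the least $\Phi_I$.

The cubes of side $\alpha$ centered at the guesses $w$ have disjoint interiors and lie in a ball of radius $3\sqrt b$. That ball has volume $O(\sqrt{b/\ell})^\ell$, so there are $O(L/\gamma)^\ell$ guesses. They can be listed one coordinate at a time.

Let $\mu'$ attain the minimum in the statement, and let $w$ be a grid point nearest to $S\xi_I(\mu')$. Then $\|w\|\le\sqrt b+\alpha\sqrt\ell/2\le2\sqrt b$, so $w$ is one of the guesses, and $\mu'$ is feasible for its program. The solution $\mu$ of that program thus has linear part no larger than that of $\mu'$. The sketches $v=S\xi_I(\mu)$ and $v'=S\xi_I(\mu')$ satisfy $\|v-v'\|\le2\alpha\sqrt\ell$ and $\|v+v'\|\le2\sqrt b$. By Lemma~\ref{lem:spectrum}(a),
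\[
\Big|\sum_l\lambda_l\big(v_l^2-(v'_l)^2\big)\Big|\le5L\cdot2\alpha\sqrt\ell\cdot2\sqrt b=20\gamma b .
\]
Together with (\ref{eqn:tail}), this gives $\Phi_I(\mu)\le\Phi_I(\mu')+22\gamma b$.
\end{proof}

Algorithm~\ref{alg:improve} needs a mixed assignment $\mu$ with
\begin{equation}\label{eqn:task}
\nu(\mu)\le3\beta\qquad\text{and}\qquad\Phi(\mu)\le\min_{\mu':\ \nu(\mu')\le\beta}\Phi(\mu')+O(\gamma\beta).
\end{equation}
Lemma~\ref{lem:guess} with $I=[n]$ and $b=\beta$ provides one. By Lemma~\ref{lem:spectrum}(b) we have $\sd_{\gamma^2}(M)\le\poly(1/\gamma)\log n$, so this takes time $n^{\poly(1/\gamma)}$.

\begin{algorithm}[t]
\caption{One Round of Improvement}\label{alg:improve}
\begin{algorithmic}[1]
\Procedure{Improve}{$D,x,B,\gamma$}\Comment{requires $B\ge\cost(x)$ and $B>0$}
\State $\beta\gets C_0B$
\For{each reference $y$ listed by Theorem~\ref{thm:reg} with $\cost(y)\le\beta$}
\State Compute $Z$, $\lin_i$, $\xi_i$ and $M$ as in Theorem~\ref{thm:sketch}
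\State Find a mixed assignment $\mu$ satisfying (\ref{eqn:task})\label{line:solve}
\For{$i=1,\dots,n$}\Comment{method of conditional expectations}
\State Replace $\mu_i$ by the point mass on a label $z_i\in Z$ that minimizes $\cost(\mu)$
\EndFor
\State Record the embedding $(y_i(z_i))_{i\in[n]}$
\EndFor
\State \Return the recorded embedding of least cost
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:improve}
There is a constant $C_1\ge1$, depending only on $p$, such that Algorithm~\ref{alg:improve} returns an embedding of cost at most $\OPT+C_1\gamma B$. It executes line~\ref{line:solve} at most $2n^2$ times, and its other steps take time $\poly(n/\gamma)$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:reg}, one of the references is $\beta$-good. Consider its iteration, and let $\mu^*$ be given by Lemma~\ref{lem:grid}. We apply Theorem~\ref{thm:sketch}(iii) to $\mu$, then (\ref{eqn:task}), then Theorem~\ref{thm:sketch}(iii) to $\mu^*$:
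\begin{align*}
\cost(\mu)&\le\cost(y)+\Phi(\mu)+O(\gamma\beta)\le\cost(y)+\Phi(\mu^*)+O(\gamma\beta)\\
&\le\cost(\mu^*)+O(\gamma\beta)\le\OPT+O(\gamma\beta).
\end{align*}
The function $\cost(\mu)$ is affine in each $\mu_i$ separately, so no step of the inner loop increases it. It can be evaluated in time $O(n^2|Z|^2)$.
\end{proof}

\subsection{Removing the Additive Error}

The error in Theorem~\ref{thm:improve} is proportional to the cost of the current embedding. It therefore shrinks geometrically under repetition, and a crude starting point is enough.

\begin{theorem}\label{thm:iterate}
Guarantee (\ref{eqn:guarantee}) can be achieved with $O(\log(n/\eps))$ calls to Algorithm~\ref{alg:improve} with $\gamma=\eps/(8C_1)$, and polynomial additional time.
\end{theorem}

\begin{proof}
For each $a\in[n]$ consider the embedding $x_i=D_{ai}$, and let $x^{(0)}$ be the cheapest of these. Let $x^*$ be optimal, and put $R_{ij}=D_{ij}-|x^*_i-x^*_j|$. If $a$ is a leftmost point of $x^*$, then $D_{ai}=x^*_i-x^*_a+R_{ai}$ for every $i$, and so
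\[
\big|\,D_{ij}-|D_{ai}-D_{aj}|\,\big|\le|R_{ij}|+|R_{ai}|+|R_{aj}| .
\]
Hence $\cost(x^{(0)})\lesssim n\cdot\OPT$.

Write $c_t=\cost(x^{(t)})$. If $c_t=0$ we stop. Otherwise we choose $B\in[c_t,2c_t]$ and let $x^{(t+1)}=\textsc{Improve}(D,x^{(t)},B,\gamma)$. Theorem~\ref{thm:improve} gives $c_{t+1}\le\OPT+(\eps/4)c_t$. Therefore
\[
c_t\le\frac{\OPT}{1-\eps/4}+4^{-t}c_0\le\big(1+\eps/2+O(4^{-t}n)\big)\,\OPT ,
\]
which is at most $(1+\eps)\OPT$ for some $t=O(\log(n/\eps))$.
\end{proof}

At this point we have a polynomial time approximation scheme, with running time $n^{\poly(1/\eps)}$.

\section{Reducing the Dimension of the Guess}\label{sec:windows}

The factor $\log n$ in the statistical dimension comes from the $\log n$ scales of indices. By Lemma~\ref{lem:spectrum}(a), distant scales barely interact. We now separate them, so that the numbers of guesses for different scales add rather than multiply.

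\begin{lemma}\label{lem:windows}
A mixed assignment satisfying (\ref{eqn:task}) can be found in time $2^{\poly(1/\gamma)}\poly(n)$.
\end{lemma}

\begin{proof}
Let $K=\lceil(L/\gamma)^2\rceil$ and $G=\lfloor\log_2n\rfloor+1$. Divide $[n]$ into the \emph{slabs} $\{i:K^t\le i<K^{t+1}\}$ for $t\ge0$. At most $G$ of them are non-empty. For an offset $o\in\{0,\dots,K-1\}$, let the \emph{buffer} $I_0$ be the union of the slabs with $t\equiv o\pmod K$. Let the \emph{windows} $I_1,\dots,I_m$ be the maximal intervals of $[n]\setminus I_0$, so $m\le G$. Indices in different windows have a whole slab between them, and so differ by a factor of at least $K$. Indices in the same window differ by a factor of at most $K^K$. By Lemma~\ref{lem:spectrum}(b),
\[
\sd_{\gamma^2}(M_{I_g})\le2L^2\gamma^{-2}(1+K\ln K)\le\poly(1/\gamma)\qquad\text{for }1\le g\le m .
\]

An \emph{allocation} gives the buffer the budget $b_0=\beta/K$, and gives the windows budgets $b_1,\dots,b_m$ that are positive multiples of $\beta/G$ with sum at most $2\beta$. There are $\binom{2G}{m}\le4^G\le4n^2$ allocations. We say that $\mu$ \emph{respects} an allocation if $\nu_{I_g}(\mu)\le b_g$ for $0\le g\le m$. This implies $\nu(\mu)\le3\beta$. Define
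\[
\Psi(\mu)=\sum_{i\in I_0}\lin_i(\mu_i)+\sum_{g=1}^m\Phi_{I_g}(\mu).
\]

\begin{claim}\label{claim:split}
If $\mu$ respects an allocation, then $|\Phi(\mu)-\Psi(\mu)|\lesssim\gamma\beta$.
\end{claim}

\begin{proof}
The difference consists of the terms of $\xi^TM\xi$ that involve the buffer, and those that involve two different windows. We have $\|\xi_{I_0}\|^2\le\beta/K$ and $\|\xi\|^2\le3\beta$. By Lemma~\ref{lem:spectrum}(a), the terms of the first kind have a sum of absolute value at most $2\|M\|\|\xi_{I_0}\|\|\xi\|\le10\sqrt3\,L\beta/\sqrt K$. For the second kind the bound is $(5L/\sqrt K)\|\xi\|^2\le15L\beta/\sqrt K$. The claim follows since $L/\sqrt K\le\gamma$.
\end{proof}

For each offset and each allocation we do the following. On the buffer, we minimize $\sum_{i\in I_0}\lin_i$ subject to $\nu_{I_0}\le b_0$ by linear programming. On each window $I_g$, we apply Lemma~\ref{lem:guess} with budget $b_g$. The resulting $\mu$ respects the allocation, and it minimizes $\Psi$ among all assignments that do so, up to an error of $\sum_gO(\gamma b_g)=O(\gamma\beta)$. We return the candidate with the least $\Phi$. The total time is $K\cdot4n^2\cdot(G+1)\cdot2^{\poly(1/\gamma)}\poly(n)$.

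Let $\mu'$ attain the minimum in (\ref{eqn:task}). The buffers of the $K$ offsets partition $[n]$, so some offset has $\nu_{I_0}(\mu')\le\beta/K$. For that offset, let $b_g$ be the least multiple of $\beta/G$ that exceeds $\nu_{I_g}(\mu')$. These budgets sum to at most $\beta+m\beta/G\le2\beta$, so they form an allocation that $\mu'$ respects. For the corresponding candidate $\mu$, two uses of Claim~\ref{claim:split} give
\[
\Phi(\mu)\le\Psi(\mu)+O(\gamma\beta)\le\Psi(\mu')+O(\gamma\beta)\le\Phi(\mu')+O(\gamma\beta).\qedhere
\]
\end{proof}

Using Lemma~\ref{lem:windows} in line~\ref{line:solve}, Theorems~\ref{thm:improve} and~\ref{thm:iterate} give our main result.

\begin{theorem}\label{thm:main}
Fix $0<p<\infty$. There is a deterministic algorithm that, given a symmetric matrix $D\in\R_{\ge0}^{n\times n}$ with zero diagonal and $\eps\in(0,1)$, runs in time $2^{\poly(1/\eps)}\poly(n)$ and returns $x\in\R^n$ such that
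\[
\sum_{i<j}\big|\,D_{ij}-|x_i-x_j|\,\big|^p\le(1+\eps)\min_{x'\in\R^n}\sum_{i<j}\big|\,D_{ij}-|x'_i-x'_j|\,\big|^p .
\]
\end{theorem}

{\bf Numerical Precision:} We have described the algorithm with exact powers, roots and eigendecompositions. For rational $p$ and $D$, approximations suffice.

The proofs use the non-zero numbers $r_i^p$ and $|\delta|^p$ inside $\omega_m$, $\phi_i$ and $\nu_i$ only up to constant factors. They can be rounded down to powers of two, which keeps their order and makes Section~\ref{sec:reg} and the budget constraints exact rational computations. The thresholds defining $\tau$, the large labels and the test $\cost(y)\le\beta$ also matter only up to constant factors.

Every other quantity is used with slack. After scaling $D$ so that $\beta=\Theta(1)$, it is enough to know the costs, the coefficients of $\lin_i$ and $\xi_i$, and the entries of $M$ to within $1/\poly(n/\gamma)$. It is also enough to diagonalize a matrix that is this close to $M_I$. The linear program for the correct guess remains feasible, since the nearest grid point is within $\alpha/2$ in each coordinate and the constraint allows $\alpha$.

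Finally, each new coordinate has the form $\pm(x_i-x_a)+\delta$, where $\delta$ is a multiple of the power of two $\tau$. Since $B\ge\OPT\gtrsim c_0/n$ in every round, all coordinates have polynomial bit length.

\end{document}
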